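# Optimal Dense-to-Sparse Reductions for Noisy Linear Equations, and Noisy k-XOR from Lattices

Claude

*Autonomous unpublished manuscript*

## Abstract

We reduce noisy linear equations over $\mathbb Z_q$ with uniform coefficients in dimension $L=\Theta(k\log_q(n/k))$ to noisy linear equations in dimension $n$ with random $k$-sparse coefficients. The reduction takes polynomial time, works for every $k\le n/q^6$, preserves the noise, and covers decision, search and refutation. For $q=(n/k)^{o(1)}$ and $2^{o(L)}$ samples it reaches $L=(1-o(1))\log_q\binom nk$, which is optimal for reductions of its kind. This removes the polylogarithmic losses in the main theorem of Bangachev, Bresler, Tiegel and Vaikuntanathan. There are two consequences.

1. Under the assumptions of that work, $k$-sparse LPN and LWE take time $n^{\Omega(k/(\log k+\log\log n))}$.
2. Suppose worst-case lattice problems take exponential quantum time. Then for **constant** $k$, noisy $k$-XOR with bias $n^{-\delta}$ takes time $n^{\Omega(k/\log(k/\delta))-1}$, although $O(n^{1+2\delta})$ samples suffice statistically. When $\delta$ is a small multiple of $k$, the bound is $n^{\Omega(k)}$.

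## 1 Introduction

A system of noisy linear equations is a pair $(A,y)$ with $y\approx As \pmod q$ for a hidden vector $s$. One may want to tell it apart from a system with random labels (*decision*), to find $s$ (*search*), or to certify that a system with random labels has no approximate solution (*refutation*).

In the *dense* setting, the rows of $A$ are uniform in $\mathbb Z_q^L$. In the *sparse* setting, they have $k$ nonzero entries among $n$. A sparse row carries about $\log\binom nk$ bits and a dense row carries $L\log q$ bits. We show that a reduction can use essentially all of the former to encode the latter.

**Theorem 1.1** (Informal; see Theorem 4.1 and Corollary 4.3). *For $n/k\ge q^6$, there is a polynomial-time reduction from dense noisy linear equations in dimension*
$$L=\Theta\Big(\log_q\tbinom nk\Big)$$
*to $k$-sparse ones in dimension $n$, for all three tasks. It preserves the noise and all but a $2^{-L/2}$ fraction of the samples. If $q=(n/k)^{o(1)}$ and there are $2^{o(L)}$ samples, one can take $L=(1-o(1))\log_q\binom nk$ and keep every sample.*

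### 1.1 Dense and Sparse LPN and LWE

Learning parity with noise (LPN) has $q=2$ and Bernoulli noise. The best known algorithm at constant noise takes time $2^{O(L/\log L)}$ [BKW03]. Learning with errors (LWE) has a larger modulus and Gaussian noise, and it inherits the hardness of worst-case lattice problems [Reg09].

Sparse LPN, also called $k$-LPN or noisy $k$-XOR, goes back to Feige and Alekhnovich [Fei02, Ale03]. Jain, Lin and Saha [JLS24] introduced sparse LWE, or $k$-LWE, and reduced to it from dense dimension $L=k$.

The closest earlier work is by Bangachev, Bresler, Tiegel and Vaikuntanathan [BBTV25]. For $q\le L^{O(1)}$ they obtain
$$L=\Theta\Big(\frac{k\log n}{\log k\,(\log k+\log\log n)}\Big),$$
provided that $k=\Omega(\log\log n)$ and $k=o(\sqrt n)$. We know of no later improvement, and recent accounts [ABK26, Ban26] still quote their bounds. Two questions remain:

> *Is the polylogarithmic loss necessary? Can a reduction from a standard problem give any hardness for constant $k$?*

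### 1.2 Main Result: Optimal Dimension

Theorem 1.1 answers the first question in the negative.

**Corollary 1.2** (Informal). *Assume that dense LPN takes time $2^{\Omega(L/\log L)}$, or respectively that dense LWE takes time $2^{\Omega(L)}$. Then $k$-LPN, or respectively $k$-LWE, takes time $n^{\Omega(k/(\log k+\log\log n))}$. This is superpolynomial once $k=\omega(\log\log n)$.*

For LPN this is the ceiling that [BBTV25, §4.3] identify for reductions that decode one equation at a time.

### 1.3 Application to Noisy k-XOR with Constant k

That ceiling comes from the speed of the BKW algorithm at constant noise, and it rises when the signal is weaker. Say that $k$-LPN has *bias* $\varepsilon$ if each label is correct with probability $(1+\varepsilon)/2$. Bresler and Harbuzova [BH26] study inverse-polynomial bias through its connection with tensor PCA.

**Theorem 1.3** (Informal; see Corollary 4.8). *Assume that approximating the length of the shortest vector of a $d$-dimensional lattice within a factor $d$ takes quantum time $2^{\Omega(d)}$. Then for all constants $k$ and $0<\delta\le k/2$, $k$-LPN with bias $n^{-\delta}$ takes time $n^{\Omega(k/\log(k/\delta))-1}$.*

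To our knowledge, this is the first statistical-computational gap for constant-arity noisy XOR based on a worst-case assumption. Worst-case hardness for *dense* LPN at small bias is known from decoding problems [BLVW19, YZ21], and [AGL26] note the lack of comparable results for sparse LPN. For a different recent use of strong LWE assumptions in Boolean learning, see [Var26].

We do not obtain hardness when $k$ and the bias are both constant. The subexponential trade-off asked for in [BBTV25, Problem 1] also remains open.

## 2 Overview of the Reduction

### 2.1 Gadget Matrices

Following [JLS24, BBTV25], we fix a matrix $G\in\mathbb Z_q^{n\times L}$ and *decode* each dense row $b$ into a sparse row $a$ with $a^\top G=b^\top$. An equation in $s$ then becomes an equation in $Gs$. The difficulty is that a uniform $b$ must yield a correctly distributed $a$.

The decoder of [JLS24] samples a support and solves for the values on it, so the support carries no information about $b$. The decoder of [BBTV25] does use the support. It encodes short words by random walks, and the mixing time of those walks costs logarithmic factors.

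### 2.2 Sliding Entries Inside Blocks

We combine the linear solving of [JLS24] with the blocks in the toy reduction of [BBTV25, §2.3]. Cut $[n]$ into blocks identified with $\mathbb Z_q^t$, and make the row of $G$ a random linear function of the position within a block.

To decode, first sample $a$ from the target distribution. Most of its entries are alone in their blocks. Moving these entries inside their blocks changes $a^\top G$ linearly, so we can solve for positions that give $b^\top$.

A few supports give a degenerate linear system, and these are underrepresented in the output. The deficit is exactly the size of a kernel. We cancel it by sampling a kernel vector first and the support second.

### 2.3 Changing the Modulus

The decoder allows any distribution of units on the support. We draw these values in proportion to the Fourier coefficients of a square wave $f:\mathbb Z_q\to\{\pm1\}$, and then hide them. Averaging over the hidden values turns a sparse equation modulo $q$ into a noisy parity of the bits $f((Gs)_i)$.

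For lattices, we run Regev's iteration [Reg09] with a constant modulus, which leaves an exponentially small bias. With $q$ constant, Theorem 1.1 gives $d=\Theta(k\log n)$, so this bias is inverse polynomial in $n$.

Several ingredients are borrowed. Labels are read as roots of unity in [BBTV25], and the Fourier decay of the square wave is familiar from hard-core predicates [AGS03]. Locating a lattice point through the acceptance probability of a distinguisher is due to Peikert, Regev and Stephens-Davidowitz [PRS17]. Lattice reductions in superpolynomial time are studied in [ABB+23].

### 2.4 Organization

Section 3 gives definitions and Section 4 states the results. Section 5 proves the main reduction, Section 6 chooses parameters, and Section 7 treats noisy $k$-XOR.

## 3 Background on Noisy Linear Equations and Lattices

We write $\log$ for $\log_2$. We suppress the rounding of real numbers, whose effect can be made exponentially small at polynomial cost.

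### 3.1 Distributions and Tasks

A *planted* instance is $(A,As+e)$. Here $A$ has $m$ independent rows, $s$ is uniform, and $e$ has i.i.d. entries from a noise distribution, with all three independent. In a *null* instance, the labels are uniform and independent of $A$.

Dense rows are uniform in $\mathbb Z_q^L$. For sparse rows, fix a polynomial-time samplable distribution $\mathcal D$ on $(\mathbb Z_q^\times)^k$. Choose a uniform $k$-set $S\subseteq[n]$, and place a sample from $\mathcal D$ on $S$ in uniformly random order. Call the resulting law $\pi$. It is invariant under permutations of $[n]$.

Decision asks to distinguish planted from null, and search asks for $s$. For refutation, fix a penalty $\mu:\mathbb Z_q\to[0,1]$ and put
$$\operatorname{val}(A,y)=\min_s\frac1m\sum_i\mu(y_i-a_i^\top s).$$
A *$\tau$-refuter* never outputs "refuted" when $\operatorname{val}\le\tau$. It succeeds when it outputs "refuted" on a null instance.

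For $k$-LPN we also use signs. A sample from $\mathsf X(\sigma,\varepsilon)$ is a uniform $k$-set $S$ and a label $Y\in\{\pm1\}$ with
$$\mathbb E[Y\mid S]=\varepsilon\prod_{i\in S}\sigma_i .$$
The planted case has uniform $\sigma\in\{\pm1\}^n$, and the null case has $\varepsilon=0$.

### 3.2 Lattices

Let $\Lambda\subset\mathbb R^d$ be a full-rank lattice with dual $\Lambda^*$ and minimum distance $\lambda_1$. The problem $\mathsf{BDD}_\alpha$ asks for the lattice vector closest to a target within distance $\alpha\lambda_1$ of $\Lambda$. We write $\ell$ for the input length.

Put $\rho_r(v)=e^{-\pi\|v\|^2/r^2}$, and let $D_{\Lambda^*,r}$ be the law on $\Lambda^*$ proportional to $\rho_r$. We use four published results.

**Fact 3.1** [Ban93, Lemma 1.5]. For all $r>0$ and $e\in\mathbb R^d$, the points of $\Lambda+e$ with norm above $r\sqrt d$ have total $\rho_r$-mass at most $2\cdot4^{-d}\rho_r(\Lambda)$.

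**Fact 3.2** [Reg09, Lemma 3.2]. If $r$ exceeds $2^{2d}$ times the largest successive minimum of $\Lambda^*$, then $D_{\Lambda^*,r}$ can be sampled in polynomial time, with statistical error $2^{-\Omega(d)}$.

**Fact 3.3** [Reg09, Lemma 3.14 and its proof]. Let $R<\lambda_1/2$. Given an oracle that returns the closest vector of $\Lambda$ for points within distance $R$ of $\Lambda$, a quantum polynomial-time algorithm samples $D_{\Lambda^*,\sqrt d/(\sqrt2R)}$, with statistical error $2^{-\Omega(d)}$.

**Fact 3.4** [MV13]. Closest vectors can be found in time $2^{O(d)}\operatorname{poly}(\ell)$.

### 3.3 Hardness Assumptions

The first two assumptions are those of [BBTV25]. They concern the task under consideration, for any constant success probability or advantage and all large dimensions.

- **(LPN)** Dense LPN at a given constant noise rate takes time $2^{\Omega(L/\log L)}$.
- **(LWE)** Dense LWE with a given modulus $q=L^{\Theta(1)}$ and given noise takes time $2^{\Omega(L)}$.
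- **(BDD)** There is $c>0$ such that, for every constant $\alpha>0$, no quantum algorithm solves $\mathsf{BDD}_\alpha$ in time $2^{cd}\operatorname{poly}(\ell)$.

For $\gamma>2\sqrt{d/\log d}$, the problem $\mathsf{GapSVP}_\gamma$ reduces to $\mathsf{BDD}_{\sqrt{d/\log d}/\gamma}$ in the same dimension [LM09]. Hence (BDD) follows from the hypothesis of Theorem 1.3. That hypothesis is of the kind used for tensor completion in [BBTV25].

A preliminary draft [Sim26] claims efficient quantum algorithms at polynomial approximation factors, and we take no position on it. Assumption (BDD) concerns only constant factors, and our other assumptions are classical.

## 4 Contributions

### 4.1 Main Reduction

There are two parameter regimes.

**Parameter Relation 1.** We require $n/k\ge q^6$ and $2\le L\le\frac1{36}k\log_q(n/k)$. We set $t=\lfloor\frac13\log_q(n/k)\rfloor$.

Here $t\ge2$, so $\log_q(n/k)<3(t+1)\le9(t-1)$. Hence $4L\le(t-1)k$.

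**Parameter Relation 2.** For some $\gamma\in(0,1/3)$, we require $t=\lfloor(1-\gamma)\log_q(n/k)\rfloor\ge1$ and $L\le(1-3\gamma)kt$. We set
$$\eta=2^k(k/n)^{\gamma^2k}+4\cdot2^{-\gamma kt}.$$

**Theorem 4.1.** *Fix $q\ge2$, any $\mathcal D$, and any noise distribution. For each of the three tasks, the dense problem in dimension $L$ with $m$ samples reduces in time $m\operatorname{poly}(n)$ to the $k$-sparse problem in dimension $n$ with $m_1$ samples and the same noise, as follows.*

*(a) Under Relation 1, $m_1=\lceil(1-2^{-L/2})m\rceil$. The advantage or success probability drops by $O(2^{-L/2})$, however large $m$ is.*

*(b) Under Relation 2, $m_1=m$. The advantage or success probability drops by $O(m\eta)$.*

*A sparse $\tau$-refuter gives a dense $(\tau m_1/m)$-refuter.*

Part (a) rests on an exact decoder. Put $Z=\sum_{h\mid q}h^{-L}$.

**Theorem 4.2.** *Under Relation 1, one can sample $G\in\mathbb Z_q^{n\times L}$ and run a decoder, both in time $\operatorname{poly}(n)$. On input $b$, the decoder either fails or returns a $k$-sparse $a$ with $a^\top G=b^\top$. With probability at least $1-3\cdot2^{-L}$, the matrix $G$ has the following properties.*

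1. *The map $s\mapsto Gs$ is injective.*
2. *For uniform $b$, each $a$ is returned with probability exactly $\pi(a)/Z$, and $Z\le1+3\cdot2^{-L}$.*
3. *For every $b$, the decoder fails with probability at most $6\cdot2^{-L}$.*

**Corollary 4.3.** *If $\log q=o(\log(n/k))$ and $\log m=o(\log_q\binom nk)$, then Theorem 4.1(b) applies with $L=(1-o(1))\log_q\binom nk$ and loss $o(1)$.*

### 4.2 Implied Hardness

Write $g=\log k+\log\log n$.

**Corollary 4.4.** *Let $k=\omega(\log\log n)$. Under (LPN), $k$-LPN takes time $n^{\Omega(k/g)}$ for $k\le\sqrt n$. Under (LWE), $k$-LWE with any $\mathcal D$ and a corresponding modulus $q=(k\log n)^{\Theta(1)}$ takes time $n^{\Omega(k/g)}$ for $k\le n^{c'}$. Here $c'>0$ depends only on the exponent of the modulus.*

The table lists the exponent of $n$ in each lower bound, up to constants. The last two rows are proved in Section 7.

| Problem | Assumption | [BBTV25] | This paper |
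|---|---|---|---|
| $k$-LPN, constant noise | (LPN) | $k/(g^2\log k)$ | $k/g$ |
| $k$-LWE | (LWE) | $k/(g\log k)$ | $k/g$ |
| $k$-LPN, bias $\frac14(\log q)^{-k}$ | (LWE), $q$ a power of two | none | $k/g$ |
| $k$-LPN, bias $n^{-\delta}$, constant $k$ | (BDD) | none | $k/\log(k/\delta)$ |

### 4.3 Tightness of the Dimension

The entropy argument of [BBTV25] extends to reductions that drop samples and choose $G$ after seeing the input.

**Proposition 4.5.** *Let $m_1\ge m/2$ and $m_1>n$. Suppose that for at least half of all $B\in\mathbb Z_q^{m\times L}$, some $m_1$ rows of $B$ can be written as $AG$, where $A$ has $n$ columns and $k$-sparse rows. Then*
$$L\le\frac{m_1}{m_1-n}\Big(\log_q\tbinom nk+k+3\Big).$$

*Proof.* Count the choices of the row set, of $A$, of $G$, and of the remaining rows. This gives
$$\tfrac12q^{mL}\le2^m\big(\tbinom nkq^k\big)^{m_1}q^{nL}q^{(m-m_1)L}.$$
Take logarithms to base $q$ and use $m+1\le3m_1$. ∎

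Thus the leading constant in Corollary 4.3 is optimal whenever $m=\omega(n)$.

### 4.4 Application to Noisy k-XOR

In the next two theorems, $q\ge4$ is a power of two.

**Theorem 4.6.** *Assume Relation 1, and let the LWE noise be symmetric with $\mathbb E\cos(2\pi e/q)\ge\frac12$. For every $\varepsilon\le\frac14(\log q)^{-k}$, dense decision LWE in dimension $L$ reduces classically to decision $k$-LPN with bias $\varepsilon$. The reduction takes time $m\operatorname{poly}(n)$, keeps all $m$ samples, and loses $O(2^{-L})$ in advantage.*

For $k=(\log\log n)^2$, for example, the bias can be $n^{-o(1)}$ and (LWE) gives superpolynomial hardness.

**Theorem 4.7.** *Assume Relation 1 with $L=d$, and let*
$$0<\varepsilon\le\tfrac12(\log q)^{-k}e^{-8\pi d/q^2}.$$
*Suppose a classical algorithm decides $k$-LPN with bias $\varepsilon$ in time $T$ with advantage at least $1/10$. Then a quantum algorithm solves $\mathsf{BDD}_{1/(3q)}$ in dimension $d$, with probability at least $2/3$, in time $(Tn\ell)^{O(1)}$. The exponent is an absolute constant.*

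**Corollary 4.8.** *Assume (BDD). There is $c_1>0$ such that, for all constants $k$ and $0<\delta\le k/2$, decision $k$-LPN with bias $n^{-\delta}$ cannot be solved with advantage $1/10$ in time $n^{c_1k/\log(k/\delta)-1}$.*

Exhaustive search needs only $O(n^{1+2\delta})$ samples. For fixed $\delta$, the corollary gives time $n^{\Omega(k/\log k)}$. If $\delta/k$ is a small fixed constant, it gives $n^{\Omega(k)}$, which matches the birthday algorithm up to the constant in the exponent.

The other two tasks yield distinguishers in the usual way. A recovered secret can be checked on $O(\varepsilon^{-2})$ fresh samples. With $m\ge100/\varepsilon^2$ samples, a planted instance is unlikely to admit a certificate that no assignment satisfies a $\frac12+\frac\varepsilon4$ fraction of the equations.

## 5 Full Reduction from Dense to Sparse Equations

### 5.1 The Gadget and Its Properties

Let $Q=q^t$. Split $[n]$ into blocks $X_1,\dots,X_{\lfloor n/Q\rfloor}$ of size $Q$ and a remainder $X_0$ of size less than $Q$. For $j\ge1$, identify $X_j$ with $\{j\}\times\mathbb Z_q^t$ and draw an independent uniform matrix $M_j\in\mathbb Z_q^{t\times L}$. Define
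$$G_{(j,c),:}=c^\top M_j,$$
and let the rows indexed by $X_0$ be zero.

For a $k$-set $S$, put
$$U(S)=\{j\ge1:|S\cap X_j|=1\},\qquad K(S)=\{u\in\mathbb Z_q^L:M_ju=0\text{ for all }j\in U(S)\}.$$
We call the elements of $S$ in the blocks of $U(S)$ *lone*. If $Gu=0$, then every $M_ju$ vanishes, so $u\in K(S)$ for every $S$.

Let $p=kQ/n$, which is at most $1$ under either relation.

**Lemma 5.1.** *For uniform $S$, we have $|U(S)|\ge k-2C$, where $C$ is stochastically dominated by $\mathrm{Bin}(k,p)$.*

*Proof.* Reveal the elements of $S$ in random order. Call an element *crowded* if it lands in $X_0$ or in a block containing an earlier element. Let $C$ count the crowded elements.

After $i<k$ steps, the next element is crowded with conditional probability at most
$$\frac{(i+1)Q-i}{n-i}\le\frac{(i+1)Q}{n}\le p.$$
All elements in $X_0$ are crowded. In any other block with at least two elements, at least half are crowded. So at most $2C$ elements are not lone. ∎

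**Lemma 5.2.** *Fix $S$ and a vector $u$ of additive order $h$. Then $\Pr_G[u\in K(S)]=h^{-t|U(S)|}$.*

*Proof.* The inner product of $u$ with a uniform vector is uniform on the subgroup of $\mathbb Z_q$ of order $h$. The event concerns $t|U(S)|$ independent such products. ∎

We also use two elementary facts. For $h\mid q$, exactly $h^L$ vectors satisfy $hu=0$. Moreover,
$$\sum_{h\ge2}h^{-D}\le2^{-D}+\int_2^\infty x^{-D}\,dx\le3\cdot2^{-D}\qquad(D\ge2).\tag{1}$$

### 5.2 Sliding

Let $a$ be a $k$-sparse vector with unit entries on its support $S$. Let $[a]$ be the set of vectors obtained by moving each lone entry anywhere in its block, keeping its value. These sets are equivalence classes. The quantities $U$, $K$ and $\pi$ are constant on each class.

The procedure $\mathsf{Slide}(a,b)$ returns a uniform $a'\in[a]$ subject to $a'^\top G=b^\top$. It fails if there is no such vector.

**Lemma 5.3.** *$\mathsf{Slide}$ runs in time $\operatorname{poly}(n)$. If $K(S)=\{0\}$, it never fails. For uniform $b$ and each $a'\in[a]$,*
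$$\Pr[\mathsf{Slide}(a,b)=a']=\frac1{|K(S)|\cdot|[a]|}.$$

*Proof.* Parametrize $[a]$ by the positions $(c_j)_{j\in U(S)}$ of the lone entries, and let $v_j$ be their values. Then
$$a'^\top G=w_0+\sum_{j\in U(S)}v_jc_j^\top M_j,$$
where $w_0$ is fixed. A uniform solution of this linear system over $\mathbb Z_q$ can be found in polynomial time using Smith normal form.

The $v_j$ are units, so the image of this affine map is a coset of the group $W$ generated by the rows of these $M_j$. The annihilator of $W$ is $K(S)$, so $|W|=q^L/|K(S)|$. In particular, the map is onto when $K(S)=\{0\}$.

Every nonempty fiber has size $|[a]|/|W|$. To return $a'$, the input must equal $G^\top a'$, and $a'$ must be chosen from its fiber. This has probability $q^{-L}|W|/|[a]|$, as claimed. ∎

### 5.3 The Plain Decoder

The *plain decoder* draws $a\sim\pi$ and returns $\mathsf{Slide}(a,b)$. Put $\eta_G=\Pr_S[K(S)\ne\{0\}]$.

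**Lemma 5.4.** *For uniform $b$, the plain decoder's output is within total variation $\eta_G$ of $\pi$, counting failure as an outcome. Under Relation 2, $\mathbb E_G\,\eta_G\le\eta$.*

*Proof.* Sum Lemma 5.3 over a class. A vector $a'$ with support $S'$ is returned with probability $\pi(a')/|K(S')|$. This proves the first claim.

Under Relation 2, we have $p\le(k/n)^\gamma$. Lemma 5.1 therefore gives
$$\Pr[C>\gamma k]\le2^kp^{\gamma k}\le2^k(k/n)^{\gamma^2k}.$$
If $C\le\gamma k$, then $t|U(S)|-L\ge\gamma kt$. By Lemma 5.2 and (1),
$$\Pr_G[K(S)\ne\{0\}]\le\sum_{h\ge2}h^{L-t|U(S)|}\le3\cdot2^{-\gamma kt},$$
provided that $\gamma kt\ge2$. If $\gamma kt<2$, then $\eta\ge1$ and there is nothing to prove. ∎

### 5.4 The Exact Decoder: Proof of Theorem 4.2

Define $\beta(u)=\Pr_S[u\in K(S)]$. Call $G$ *good* if
$$\beta(u)\le\operatorname{ord}(u)^{-2L}\quad\text{for all }u\in\mathbb Z_q^L.$$

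**Lemma 5.5.** *Under Relation 1, $G$ is good with probability at least $1-3\cdot2^{-L}$.*

*Proof.* Let $u$ have order $h\ge2$. Relation 1 gives $pq^{2t}\le1$. By Lemmas 5.1 and 5.2,
$$\mathbb E_G\beta(u)\le h^{-tk}\,\mathbb E\,q^{2tC}\le h^{-tk}(1+pq^{2t})^k\le h^{-(t-1)k}\le h^{-4L}.$$
By Markov's inequality, $\beta(u)>h^{-2L}$ with probability at most $h^{-2L}$. A union bound over $u$ gives at most $\sum_{h\ge2}h^{-L}$. Apply (1). ∎

**Algorithm 1 (Exact decoding).** On input $b$:

1. Draw a divisor $h$ of $q$ with probability $h^{-L}/Z$.
2. Draw $u$ uniformly subject to $hu=0$. Fail unless $\operatorname{ord}(u)=h$.
3. Continue with probability $\min\{1,h^{2L}\beta(u)\}$, and otherwise fail.
4. Draw $S$ uniformly among the $k$-sets with $u\in K(S)$.
5. Place a sample from $\mathcal D$ on $S$ in random order to obtain $a$. Return $\mathsf{Slide}(a,b)$.

**Running time.** Since $q\le n$, its divisors can be listed. Let $N_u$ be the number of blocks with $M_ju\ne0$. The condition $u\in K(S)$ says that none of these blocks meets $S$ exactly once. Hence $\binom nk\beta(u)$ is the coefficient of $x^k$ in
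$$(1+x)^{n-N_uQ}\big((1+x)^Q-Qx\big)^{N_u}.$$
Coefficients of the partial products allow us to sample $S$ one block at a time. All of this takes time $\operatorname{poly}(n)$.

**Correctness.** Let $G$ be good. Then $\beta(u)<1$ for every $u\ne0$, so $G$ is injective.

A given $u$ of order $h$ reaches step 4 with probability
$$\frac{h^{-L}}Z\cdot h^{-L}\cdot h^{2L}\beta(u)=\frac{\beta(u)}Z.$$
Therefore a given $S$ is drawn with probability
$$\sum_{u\in K(S)}\frac{\beta(u)}Z\cdot\frac1{\beta(u)\binom nk}=\frac{|K(S)|}{Z\binom nk}.\tag{2}$$
So a given $a$ is passed to $\mathsf{Slide}$ with probability $\pi(a)|K(S)|/Z$. Sum Lemma 5.3 over the class of $a'$. The factor $|K(S)|$ cancels, leaving $\pi(a')/Z$. Together with (1), this proves property 2.

Finally, goodness gives $\eta_G\le\sum_{u\ne0}\beta(u)\le Z-1$. By (2), the algorithm reaches $\mathsf{Slide}$ with $K(S)=\{0\}$ with probability
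$$\frac{1-\eta_G}Z\ge1-2(Z-1).$$
In that case it succeeds for every $b$. This proves property 3. ∎

### 5.5 Decision, Search, and Refutation: Proof of Theorem 4.1

Draw $G$ and a uniform $z\in\mathbb Z_q^n$. Decode every row $b_i$ independently, using Algorithm 1 in case (a) and the plain decoder in case (b). Abort if fewer than $m_1$ rows succeed. Otherwise, output the first $m_1$ successful pairs
$$(a_i,\;y_i+a_i^\top z).$$
The mask $z$ is used as in [BBTV25].

**The rows.** In case (a), condition on $G$ being good. The expected number of failures is at most $3\cdot2^{-L}m$. By Markov's inequality, we abort with probability at most $3\cdot2^{-L/2}$. Conditioned on which rows succeed, the output rows are exactly i.i.d. from $\pi$.

In case (b), the rows are within total variation $m\eta_G$ of $m$ independent draws from $\pi$. The expectation of this error over $G$ is at most $m\eta$.

**Decision.** The decoder does not see the labels. Null labels therefore remain uniform and independent of the rows. Planted labels become $a_i^\top(Gs+z)+e_i$, where $Gs+z$ is uniform and independent of the rows and the noise.

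**Search.** From $Gs+z$ we obtain $Gs$, and then $s$ if $G$ is injective. Good matrices are injective. In case (b), a non-injective $G$ has $\eta_G=1$, so it is already counted in the error.

**Refutation.** For every input, every $G$ and every $s$, the vector $Gs+z$ has the same residual on a retained equation as $s$ had originally. So the output has value at most $m/m_1$ times that of the input. Run the sparse refuter, and give no certificate on an abort. This is always sound at level $\tau m_1/m$. Its success on null instances follows from the decision analysis. ∎

## 6 Parameter Instantiations

*Proof of Corollary 4.3.* Put $E=k\log(n/k)$. The hypotheses give $n/k\to\infty$, so $k=o(E)$ and $\log\binom nk=(1+o(1))E$. They also give $E/\log q\to\infty$.

Let $\gamma\to0$ slowly enough that
$$\gamma^2E=\omega(k+\log m)\qquad\text{and}\qquad\gamma E/\log q=\omega(1+\log m).$$
Then $kt=(1-o(1))E/\log q$ and $m\eta\to0$. Take $L=\lfloor(1-3\gamma)kt\rfloor$. ∎

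*Proof of Corollary 4.4.* By Theorem 4.1(a), a sparse algorithm with time $T$ gives a dense algorithm with time $T\operatorname{poly}(n)$.

For LPN, Relation 1 permits $L=\Theta(k\log n)$. Then $L/\log L=\Theta(k\log n/g)$.

For LWE, take $L$ to be a sufficiently small multiple of $k\log n/g$. Then $\log q=O(g)$, and $q^6\le n/k$ holds when $c'$ is small. So Relation 1 holds.

In both cases $T\operatorname{poly}(n)\ge n^{\Omega(k/g)}$. Since $k/g\to\infty$, the polynomial factor is absorbed. ∎

## 7 Hardness of Noisy k-XOR from Lattices

Throughout this section, $q\ge4$ is a power of two, $\omega=e^{2\pi i/q}$, and Relation 1 holds. We draw $G$ once and assume it is good, which costs $3\cdot2^{-L}$ in probability.

### 7.1 From Modulus q to Modulus 2

A *phase sample* with secret $s$ and strength $\theta\in[0,1]$ is a pair $(b,w)$ such that $b$ is uniform in $\mathbb Z_q^L$, $|w|=1$, and $\mathbb E[w\mid b]=\theta\,\omega^{b^\top s}$.

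We call a pair with $|w|=1$ an *$\eta'$-approximate* phase sample if
$$\sum_{b_0}\big|\Pr[b=b_0]-q^{-L}\big|\le\eta',\qquad\sum_{b_0}\big|\mathbb E[w\mathbf 1_{b=b_0}]-q^{-L}\theta\,\omega^{b_0^\top s}\big|\le\eta'.$$

Let $f:\mathbb Z_q\to\{\pm1\}$ equal $1$ on $\{0,\dots,q/2-1\}$ and $-1$ elsewhere.

**Lemma 7.1.** *There is an explicit $\phi\in[\frac12(\log q)^{-k},1]$ with the following property. Given $z\in\mathbb Z_q^n$, a $\operatorname{poly}(n)$-time map turns a phase sample into a sample from $\mathsf X(\sigma,\phi\theta)$, where $\sigma_i=f((Gs+z)_i)$. On an $\eta'$-approximate input, the total variation error is at most $\eta'$.*

*Proof.* Write $f(x)=\sum_\xi\hat f(\xi)\omega^{\xi x}$. Since $f(x+q/2)=-f(x)$, the even coefficients vanish. For odd $\xi$ with $|\xi|<q/2$, summing a geometric series gives
$$|\hat f(\xi)|=\frac2{q|\sin(\pi\xi/q)|}\le\frac1{|\xi|}.$$
The reciprocals of the odd integers in $[2^j,2^{j+1})$ sum to at most $1/2$ for $j\ge1$. Hence $F=\sum_\xi|\hat f(\xi)|$ satisfies
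$$1\le F\le2\big(1+\tfrac12(\log q-2)\big)=\log q.$$

Odd residues are units. We may therefore let $\mathcal D$ have independent coordinates, each equal to $\xi$ with probability $|\hat f(\xi)|/F$. Run Algorithm 1 on $b$. If it returns $a$ with support $S$, compute
$$w'=w\,\omega^{a^\top z}\prod_{i\in S}\frac{\hat f(a_i)}{|\hat f(a_i)|}.$$
Output $S$ and a sign $Y$ with mean $\operatorname{Re}w'$. If it fails, output an independent uniform set and a uniform sign.

Conditioned on success, $a$ has law $\pi$ and $\mathbb E[w\mid a]=\theta\,\omega^{a^\top Gs}$. Averaging over the independent values $a_i$ gives
$$\mathbb E[w'\mid S,\text{success}]=\theta\prod_{i\in S}\sum_\xi\frac{\hat f(\xi)}F\,\omega^{\xi(Gs+z)_i}=\theta F^{-k}\prod_{i\in S}\sigma_i.$$
Success has probability $1/Z$ and is independent of the output set. So we can take $\phi=F^{-k}/Z$, and $Z<2$ gives the stated bound.

For the last claim, fix $(b,w)$. The probability of an output $(S,Y)$ has the form
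$$P_0(S,Y\mid b)+\operatorname{Re}\big(wP_1(S,Y\mid b)\big),$$
where $P_0$ is a probability distribution and $\sum_{S,Y}|P_1|\le1$. The two approximation bounds thus change the output law by at most $2\eta'$ in $\ell_1$. ∎

We can multiply the bias by any known $\lambda\in[0,1]$, by replacing each label with a uniform sign with probability $1-\lambda$.

*Proof of Theorem 4.6.* Map each sample $(b,y)$ to $(b,\omega^y)$. This is a phase sample. Its strength is $\mathbb E\cos(2\pi e/q)\ge\frac12$ in the planted case and $0$ in the null case.

Apply Lemma 7.1 with one uniform $z$. Since $f$ is balanced, $\sigma$ is uniform. Then lower the bias to $\varepsilon$. ∎

### 7.2 A Distinguisher Measures the Bias

Fix the distinguisher in Theorem 4.7, and let $m\le T$ be its number of samples.

**Lemma 7.2.** *Suppose we have independent samples from $\mathsf X(\sigma,\vartheta)$, with $\sigma$ and $\vartheta\in[\varepsilon,1]$ unknown. For $\zeta\in(0,1]$, we can estimate $\ln\vartheta$ within $\zeta$, with failure probability $2^{-j}$, in time $\operatorname{poly}(T,n,1/\zeta,j)$.*

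*Proof.* Let $P(x)$ be the acceptance probability at bias $x$ with a uniform secret. Then $|P(\varepsilon)-P(0)|\ge1/10$. By coupling the labels, $P$ is $m$-Lipschitz.

We can rerandomize the secret of a batch of samples by multiplying each label by $\prod_{i\in S}\sigma'_i$, for one uniform $\sigma'$ per batch. We can thus estimate $P(\lambda\vartheta)$ for any known $\lambda\in[0,1]$. By generating our own samples, we can also estimate $P(\lambda\vartheta')$ for any known $\vartheta'$.

Put $J=\lceil\zeta^{-1}\ln(20m)\rceil$ and $\Delta=1/(20J)$. We claim that if $\vartheta_1,\vartheta_2\in[\varepsilon,1]$ and $\nu=\vartheta_2/\vartheta_1\le e^{-\zeta}$, then
$$|P(\lambda\vartheta_1)-P(\lambda\vartheta_2)|\ge\Delta\quad\text{for some }\lambda\in[0,1].\tag{3}$$
Indeed, $|P(\varepsilon)-P(\nu^J\varepsilon)|\ge1/10-m\nu^J\ge1/20$. So some $0\le i<J$ satisfies $|P(\nu^i\varepsilon)-P(\nu^{i+1}\varepsilon)|\ge\Delta$. Take $\lambda=\nu^i\varepsilon/\vartheta_1$.

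Now take grids of mesh $\Delta/(10m)$ for $\lambda\in[0,1]$ and for candidates $\vartheta'\in[\varepsilon,1]$. Estimate every $P(\lambda\vartheta)$ and $P(\lambda\vartheta')$ within $\Delta/10$, using Hoeffding's inequality. Return $\ln\vartheta'$ for a candidate whose estimated discrepancies are all at most $\Delta/2$.

The candidate nearest $\vartheta$ has estimated discrepancies at most $0.3\Delta$, so one exists. By (3), any candidate with $|\ln(\vartheta'/\vartheta)|\ge\zeta$ has an estimated discrepancy of at least $0.6\Delta$. ∎

### 7.3 Decoding a Lattice: Proof of Theorem 4.7

Let $\mathbf B$ be a basis of $\Lambda$. Call a width $r$ *admissible* if $r>2q\sqrt d/\lambda_1$. The next computation follows [Reg09], keeping only one Fourier coefficient of the noise.

**Lemma 7.3.** *Let $r$ be admissible, and let $x=\mathbf Bs+e$ with $s\in\mathbb Z^d$ and $\|e\|\le\lambda_1/2$. For $v\sim D_{\Lambda^*,r}$, put*
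$$b=\mathbf B^\top v\bmod q,\qquad w=e^{2\pi i\langle v,x\rangle/q}.$$
*Then $(b,w)$ is an $O(4^{-d})$-approximate phase sample with secret $s\bmod q$ and strength $\rho_{q/r}(e)$.*

*Proof.* We have $w=\omega^{b^\top s}e^{2\pi i\langle v,e\rangle/q}$. The vectors giving a fixed $b$ form a coset $v_b+q\Lambda^*$. With $V=(r/q)^d\det\Lambda$, Poisson summation gives
$$\sum_{v\in v_b+q\Lambda^*}\rho_r(v)e^{2\pi i\langle v,e\rangle/q}=V\sum_{u\in\Lambda}\rho_{q/r}(u-e)\,e^{2\pi i\langle v_b,u\rangle/q}.\tag{4}$$
For $u\ne0$, we have $\|u-e\|\ge\lambda_1/2>(q/r)\sqrt d$. Fact 3.1 with shift zero gives $\rho_{q/r}(\Lambda)\le2$. With shift $-e$, it then bounds the total modulus of the terms $u\ne0$ by $4^{1-d}$.

So (4) equals $V(\rho_{q/r}(e)+O(4^{-d}))$, uniformly in $b$. Setting $e=0$ shows that each coset has mass $V(1+O(4^{-d}))$. Divide by the total mass and sum the errors over the $q^d$ cosets. ∎

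The algorithm below uses at most $N=(Tn\ell)^{O(1)}$ steps and samples in total. We may assume that $N\le2^{c_0d}$, for a sufficiently small absolute constant $c_0$, and that $d$ is large. Otherwise Fact 3.4 already runs in time $(Tn\ell)^{O(1)}$. Under this assumption, $N$ errors of size $2^{-\Omega(d)}$ still sum to $2^{-\Omega(d)}$.

**Lemma 7.4.** *Let $r$ be admissible and put $R=\sqrt{2d}/r$. Given independent samples from $D_{\Lambda^*,r}$, one can find the lattice vector closest to any given point within distance $R$ of $\Lambda$. This succeeds with probability at least $2/3$ and takes time $(Tn\ell)^{O(1)}$, when $r$ and the point have $\operatorname{poly}(\ell)$ bits.*

*Proof.* Admissibility and $q\ge4$ give $2R<\lambda_1/2$.

*Measuring distances.* Consider a point at distance $D\le2R$ from $\Lambda$. Lemmas 7.3 and 7.1, with $z=0$, give independent $k$-LPN samples, each with error $O(4^{-d})$. Their bias is
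$$\vartheta=\phi\exp\Big(-\frac{2\pi dD^2}{q^2R^2}\Big)\ge\phi\,e^{-8\pi d/q^2}\ge\varepsilon.$$
Lemma 7.2 with $\zeta=q^{-2}$ therefore estimates $D^2$ within $R^2/(2\pi d)$.

*Finding the lattice point.* Let $x=u+e$ with $u\in\Lambda$ and $\|e\|\le R$. Measure the squared distances of $x\pm R\mathbf e_i$, where $\mathbf e_i$ is the $i$-th standard basis vector. Both points have $u$ as their closest lattice vector, and
$$\|e+R\mathbf e_i\|^2-\|e-R\mathbf e_i\|^2=4R\langle e,\mathbf e_i\rangle.$$
This gives each coordinate of $e$ within $R/(4\pi d)$. The resulting estimate $\hat e$ satisfies $\|\hat e-e\|\le R/4$.

The point $2(x-\hat e)$ is within $R/2$ of $2u\in\Lambda$, so we can repeat with fresh samples. After $j$ rounds, we know $2^ju$ within distance $R$, and hence $u$ within distance $2^{-j}R$. For some $j=\operatorname{poly}(\ell)$, rounding in the basis $\mathbf B$ returns $u$. We set the failure probabilities in Lemma 7.2 small enough for a union bound over all measurements. ∎

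*Proof of Theorem 4.7.* We first halve an admissible width $r$.

Repeat the algorithm of Lemma 7.4 independently $\operatorname{poly}(\ell)$ times and take a majority vote. Apply a union bound over all inputs of the polynomial bit length queried in Fact 3.3. With probability at least $1-2^{-d}$ over the samples and coins, fixing them gives a deterministic circuit that is correct on every such input within distance $R$ of $\Lambda$.

Use this circuit as the oracle in Fact 3.3. Each run produces a sample from $D_{\Lambda^*,r/2}$, because $\sqrt d/(\sqrt2R)=r/2$. Independent runs supply all the samples needed for the next circuit.

Start at an admissible width $r_0=2^{\operatorname{poly}(\ell)}$ that is large enough for Fact 3.2. Halve the width for $\operatorname{poly}(\ell)$ rounds, enough to pass the admissibility threshold, and impose the time bound in every round. In each round, also run the current decoder on the BDD target. Return the closest lattice vector found.

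The last admissible width satisfies $r\le4q\sqrt d/\lambda_1$. In that round,
$$R\ge\frac{\sqrt2\,\lambda_1}{4q}>\frac{\lambda_1}{3q},$$
so the correct vector is found. Later rounds cannot produce a closer one. The errors from the gadget, the circuits and the Gaussian samplers sum to $2^{-\Omega(d)}$. ∎

### 7.4 Implied Hardness: Proof of Corollary 4.8

Let $q$ be the least power of two that is at least $2k/\delta$. Since $k/\delta\ge2$, we have
$$q\ge4,\qquad q^2\ge4k/\delta,\qquad\log q\le3\log(k/\delta).$$
Given a large $d$, let $n$ be the least integer with $k\log_q(n/k)\ge36d$. Then Relation 1 holds with $L=d$. Moreover,
$$\frac{8\pi d}{q^2}\le\frac{8\pi k\log n}{72\,q^2}\le\frac\delta2\ln n.$$
As $k$ and $q$ are constants, $\varepsilon=n^{-\delta}$ satisfies the hypothesis of Theorem 4.7 for all large $d$.

Suppose a distinguisher runs in time $T\le n^{c_1k/\log(k/\delta)-1}$. Since $\log n=36d\log q/k+O(1)$, we get $Tn=O(2^{108c_1d})$. Theorem 4.7 then solves $\mathsf{BDD}_{1/(3q)}$ in quantum time $2^{O(c_1d)}\operatorname{poly}(\ell)$, with an absolute constant in the exponent. For small enough $c_1$, this contradicts (BDD). ∎
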